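\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\setlist[enumerate]{leftmargin=1cm}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\DL{DL}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calX}{\mathcal{X}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newenvironment{restated}[2]{\par\medskip\noindent\textbf{#1~\ref{#2}.}\ }{\par\medskip}

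\title[Groups Quasi-Isometric to Lamplighters]{The Algebraic Structure of Groups \\ Quasi-Isometric to Lamplighters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group which is quasi-isometric to a lamplighter group $F\wr\bbZ$ is virtually of the form $L\rtimes\bbZ$, where $L$ is locally finite of finite exponent, and nilpotent if $|F|$ is a prime power. In particular, every group quasi-isometric to $C_{2}\wr\bbZ$ is virtually solvable, and we determine all $F$ for which the same is true. The proof describes $L$ by the tower of its local actions on finite pieces of a Diestel--Leader graph. It also applies to uniform lattices in horocyclic products of any number of trees, and shows that $\bbZ$-systems of finite $p$-groups, which arise from Moufang twin trees, are nilpotent. Finally, we prescribe local actions to obtain continuum many groups quasi-isometric to $A_{5}\wr\bbZ$ all of whose proper quotients are cyclic.
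\end{abstract}

\maketitle

\section*{Introduction}

A basic task of geometric group theory is to describe, in algebraic terms, the finitely generated groups that are quasi-isometric to a given one. Among solvable groups, this was achieved for nilpotent groups by Gromov \cite{Gro81}, for solvable Baumslag--Solitar groups by Farb--Mosher \cite{FM99} and for lattices in $\mathrm{Sol}$ by Eskin--Fisher--Whyte \cite{EFW12,EFW13}. The general polycyclic case is treated in the recent preprint \cite{Ope26}. In each instance, the groups in question are again virtually solvable.

Erschler \cite{Dyu00} observed that virtual solvability is nevertheless not a quasi-isometry invariant. The standard examples are \emph{lamplighter groups} $F\wr\bbZ$, where $F$ is a non-trivial finite group: The groups $C_{60}\wr\bbZ$ and $A_{5}\wr\bbZ$ share a Cayley graph, the Diestel--Leader graph $\DL_{2}(60)$.

\vspace{0.2cm}
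By Eskin--Fisher--Whyte, a finitely generated group quasi-isometric to $F\wr\bbZ$ virtually acts properly and cocompactly on a Diestel--Leader graph, see Theorem~\ref{thm:efw}. Cornulier--Fisher--Kashyap \cite{CFK12} call the resulting lattices \emph{cross-wired lamplighters}. They show that such a lattice is virtually of the form $L\rtimes\bbZ$ with $L$ locally finite, and characterize the semidirect products that occur by the existence of a certain pair of subgroups of $L$. They also use the Heisenberg group to give examples which are not virtually wreath products.

These results leave open what kind of group $L$ is. To our knowledge, it has not been known whether its elements have bounded order, nor whether a group quasi-isometric to the classical lamplighter $C_{2}\wr\bbZ$ has to be virtually solvable. We answer both questions in the affirmative. Say that $n\in\bbN$ has \emph{solvable support} if there is no non-abelian finite simple group all of whose prime divisors divide $n$. This holds when $n$ has at most two prime divisors, by Burnside's theorem, and when $n$ is odd, by the Feit--Thompson theorem.

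\begin{restated}{Theorem}{thm:qi}
Let $F$ be a non-trivial finite group and $\Gamma$ a finitely generated group quasi-isometric to $F\wr\bbZ$. Then $\Gamma$ has a finite index subgroup $L\rtimes\bbZ$ such that
\begin{enumerate}[(i)]
 \item $L$ is locally finite of finite exponent,
 \item $L$ is solvable if $|F|$ has solvable support, and
 \item $L$ is a nilpotent $p$-group if $|F|$ is a power of the prime $p$.
\end{enumerate}
In particular, $\Gamma$ satisfies a law of the form $[x^{m},y^{m}]^{e}=1$.
\end{restated}

The assumptions on $|F|$ cannot be relaxed. Thus Erschler's construction is the only obstruction to solvability in the quasi-isometry class of a lamplighter group.

\begin{restated}{Corollary}{cor:sharp}
Let $F$ be a non-trivial finite group. Every finitely generated group quasi-isometric to $F\wr\bbZ$ is
\begin{enumerate}[(i)]
 \item virtually solvable if and only if $|F|$ has solvable support,
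 \item virtually nilpotent-by-abelian if and only if $|F|$ is a prime power.
\end{enumerate}
\end{restated}

Our approach has parallels with Tornier's work \cite{Tor23} on groups acting on trees. There, a group is encoded by the tower of finite groups it induces on balls of increasing radius. Global properties are read off from a compatibility condition (C) and a discreteness condition (D) on this tower, and new groups are built from local actions that are constant on the blocks of a partition. In a Diestel--Leader graph, we consider finite subgraphs known as tetrahedra. Their stabilizers in $L$ form a tower of finite groups $L[i,j]$, which we call \emph{windows}. The resulting notion of a \emph{window system} (Definition~\ref{def:window}) is essentially the criterion of \cite{CFK12}. Its \emph{index} $q$ is the factor by which large windows grow in one step.

Compatibility and discreteness pull in opposite directions. For example, suppose that $L$ is perfect. By compatibility, this is witnessed inside a single window and propagates to all others, so that the commutator subgroup of every window contains a slightly shorter window. If the windows are solvable, their derived length therefore grows linearly. By discreteness, their order grows only exponentially, which is too slow. Section~\ref{sec:structure} develops this observation into the following result.

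\begin{restated}{Theorem}{thm:structure}
Let $L$ be a window system of index $q$. Then
\begin{enumerate}[(i)]
 \item $L$ has finite exponent,
 \item if $q$ has solvable support, $L$ has a characteristic solvable subgroup of finite index, and
 \item if $q$ is a power of the prime $p$, then $L$ has a characteristic nilpotent $p$-subgroup of finite index.
\end{enumerate}
\end{restated}

Besides Theorem~\ref{thm:qi}, Section~\ref{sec:applications} contains two further applications. One is the analogous statement for uniform lattices in the horocyclic products $\DL_{r}(d)$ of Bartholdi--Neuhauser--Woess \cite{BNW08}, see Theorem~\ref{thm:lattices}. The other concerns $\bbZ$-systems, which axiomatize the groups generated by the root groups at one end of an apartment in a Moufang twin tree. Gr\"uninger--Horn--M\"uhlherr \cite{GHM16} prove that they are nilpotent of class at most $2$ when the root groups have prime order $p$. For further work on $\bbZ$-systems, see Parr's thesis \cite{Par}.

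\begin{restated}{Corollary}{cor:z_systems}
A $\bbZ$-system of finite groups has finite exponent. A $\bbZ$-system of finite $p$-groups is nilpotent.
\end{restated}

Another close relative of Theorem~\ref{thm:structure}(iii) is the theorem of Gl\"ockner--Willis \cite{GW21} that locally pro-$p$ contraction groups are nilpotent. We do not use it. The closure of $L$ in the automorphism group of one of the two trees need not be a contraction group, see Remark~\ref{rem:not_contraction}.

\vspace{0.2cm}
Finally, one might hope that $L$ is always assembled from restricted direct powers of finite groups. Partitioning a circle into arcs shows that it need not even have a non-trivial finite normal subgroup.

\begin{restated}{Theorem}{thm:rotation}
Let $F$ be a non-abelian finite simple group. There are continuum many pairwise non-isomorphic finitely generated groups which are quasi-isometric to $F\wr\bbZ$ and all of whose proper quotients are cyclic.
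\end{restated}

We do not attempt a classification up to isomorphism. A possible strengthening of Theorem~\ref{thm:structure}(i), which we have not been able to prove, is stated as Question~\ref{q:cross}.

\section{Preliminaries}

We fix notation, prove three elementary lemmas on finite groups, and state the two results on Diestel--Leader graphs that we rely on.

\subsection{Finite Groups}\label{sec:finite_groups}

Let $H$ be a group and $e\in\bbN$. Write $H^{e}$ for the subgroup generated by all $e$-th powers and put
\[
 D_{e}(H):=[H^{e},H^{e}],\qquad D_{e}^{0}(H):=H,\qquad D_{e}^{k+1}(H):=D_{e}(D_{e}^{k}(H)).
\]
The group $D_{e}(H)$ is characteristic in $H$ and contained in $[H,H]$. The operator $D_{e}$ preserves inclusions and commutes with homomorphic images and ascending unions. We call $H$ \emph{$e$-solvable} if $D_{e}^{k}(H)=1$ for some $k$. Thus $1$-solvable means solvable, and $e$-solvability passes to subgroups and quotients.

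If $H$ is finite and $e$-solvable then the series $(D_{e}^{k}(H))_{k}$ decreases strictly until it is trivial, so $D_{e}^{|H|}(H)=1$. If all non-abelian simple sections of a finite group have exponent dividing $e$ then the group is $e$-solvable: Every non-trivial subgroup $H$ has a simple quotient $S$, and $D_{e}(S)=1$ shows that $D_{e}(H)\neq H$.

\vspace{0.2cm}
It is classical that the order of a finite solvable group is superexponential in its derived length, see \cite{Hal34} for $p$-groups. The following crude version is enough for us.

\begin{lemma}\label{lem:length}
Let $K$ be a finite $e$-solvable group and $k,m\in\bbN$. If $D_{e}^{k}(K)\neq 1$ then $|K|\ge m^{(k-m!)/2}$.
\end{lemma}

\begin{proof}
Put $K_{j}:=D_{e}^{j}(K)$. It suffices to show that $X:=K_{j}/K_{j+2}$ has order greater than $m$ whenever $m!\le j<k$. Suppose $|X|\le m$. Then $K/C_{K}(X)$ is $e$-solvable of order at most $m!$, so $K_{j}\le K_{m!}\le C_{K}(X)$. Hence $X$ is abelian and $K_{j+1}\le[K_{j},K_{j}]\le K_{j+2}$. The series is therefore stationary from $K_{j+1}$ on, which forces $K_{j+1}=1$. This contradicts $K_{k}\neq 1$.
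\end{proof}

The next lemma plays the same role for modules. Its proof is the usual leading term argument.

\begin{lemma}\label{lem:loewy}
Let $A$ be a finite elementary abelian $p$-group, $I$ the augmentation ideal of $\bbF_{p}A$ and $V$ an $\bbF_{p}A$-module. If $I^{k}V\neq 0$ then $\dim V\ge 2^{k/(p-1)}$.
\end{lemma}

\begin{proof}
Let $a_{1},\ldots,a_{s}$ be a basis of $A$. The elements $x_{i}:=a_{i}-1$ commute, generate $I$ and satisfy $x_{i}^{p}=0$. Increasing $k$, we may assume $I^{k+1}V=0$. Pick $v\in V$ with $I^{k}v\neq 0$, and let $\alpha$ be the lexicographically largest multi-index of degree $k$ with $x^{\alpha}v\neq 0$. All entries of $\alpha$ are at most $p-1$, so at least $k/(p-1)$ of them are non-zero. It therefore suffices to show that the vectors $x^{\beta}v$, where $0\le\beta\le\alpha$ entrywise, are linearly independent.

Suppose $\sum_{\gamma}c_{\gamma}x^{\gamma}v=0$ is a non-trivial relation among them. Among the indices of least degree with non-zero coefficient, let $\beta$ be the lexicographically smallest, and multiply by $x^{\alpha-\beta}$. The terms of larger degree vanish since $I^{k+1}V=0$. The other terms of the same degree vanish since $\alpha-\beta+\gamma$ is lexicographically larger than $\alpha$. What remains is $c_{\beta}x^{\alpha}v=0$, a contradiction.
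\end{proof}

Let $\calX$ be either the class of finite $p$-groups or the class of finite solvable groups. For a finite group $K$, let $O_{\calX}(K)$ denote its largest normal subgroup in $\calX$. Note that $K\cap O_{\calX}(K')\le O_{\calX}(K)$ whenever $K\le K'$.

\begin{lemma}\label{lem:radical}
Let $b\in\bbN$ and let $L$ be an ascending union of finite groups $K_{n}$ with $[K_{n}:O_{\calX}(K_{n})]\le b$. Then $L$ has a characteristic subgroup of index at most $b$ whose finite subgroups all lie in $\calX$.
\end{lemma}

\begin{proof}
Let $R$ be the set of all $x\in L$ which lie in $O_{\calX}(K)$ for every finite subgroup $K$ containing $x$. It is preserved by $\Aut(L)$. Let $K\le L$ be finite. For every $x\in K\backslash R$, pick a finite subgroup $K_{x}\ni x$ with $x\notin O_{\calX}(K_{x})$, and let $K_{n}$ contain $K$ and all $K_{x}$. Then $K\cap R=K\cap O_{\calX}(K_{n})$. This is a subgroup of index at most $b$ in $K$ which lies in $\calX$. Since every finite subset of $L$ is contained in some such $K$, the assertion follows.
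\end{proof}

\subsection{Diestel--Leader Graphs}

Let $d\ge 2$ and let $T$ be the $(d+1)$-regular tree with a distinguished end $\xi$. Every vertex has one \emph{parent}, its neighbour in the direction of $\xi$, and $d$ \emph{children}. We use the terms \emph{ancestor} and \emph{descendant} accordingly. Fix an integer valued \emph{height} function $h$ which increases by $1$ from a vertex to its parent.

For $g\in\Aut(T)_{\xi}$, the number $\beta(g):=h(gx)-h(x)$ does not depend on the vertex $x$, and $\beta$ is a homomorphism. If $\beta(g)=0$ then $g$ fixes all sufficiently high ancestors of any given vertex, and if it fixes a vertex then it fixes all its ancestors. If $\beta(g)\neq 0$ then $g$ translates along an axis which contains exactly one vertex of each height.

Let $r\ge 2$. The \emph{horocyclic product} $\DL_{r}(d)$ is the connected graph whose vertices are the $r$-tuples of vertices of $T$ with heights summing to $0$. Two of them are adjacent if one arises from the other by replacing one entry with its parent and another with a child. The \emph{Diestel--Leader graph} is $\DL_{2}(d)$. The group
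\[
 \calA_{r}(d):=\big\{(g_{1},\ldots,g_{r})\in(\Aut(T)_{\xi})^{r}\ \big|\ \beta(g_{1})+\cdots+\beta(g_{r})=0\big\}
\]
acts on $\DL_{r}(d)$ by automorphisms.

\begin{theorem}[{\cite{BNW08}}]\label{thm:bnw}
The group $\calA_{r}(d)$ has finite index in $\Aut(\DL_{r}(d))$.
\end{theorem}

An action by graph automorphisms is \emph{geometric} if it has finite vertex stabilizers and finitely many vertex orbits. A group that acts geometrically on a connected, locally finite graph is finitely generated and quasi-isometric to the graph.

\begin{theorem}[{\cite{EFW07,EFW13}}]\label{thm:efw}
Let $F$ be a non-trivial finite group and $\Gamma$ a finitely generated group quasi-isometric to $F\wr\bbZ$. Then there are $d,a,b\in\bbN$ with $d^{a}=|F|^{b}$ such that a finite index subgroup of $\Gamma$ acts geometrically on $\DL_{2}(d)$.
\end{theorem}

\section{Window Systems}\label{sec:windows}

In this section, we introduce the towers of finite groups that we work with, show that they account for all geometric actions on Diestel--Leader graphs, and give examples. The definition and the correspondence of Section~\ref{sec:universality} for $r=2$ are due, in a different language, to \cite{CFK12}. We include proofs since we need the precise value of the index.

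\subsection{Definition and Basic Properties}

\begin{definition}\label{def:window}
A \emph{window system} is a group $L$ together with an automorphism $\tau$ and subgroups $P,N\le L$ such that
\begin{enumerate}[(i)]
 \item $\tau P$ is a finite index subgroup of $P$, and $N$ is a finite index subgroup of $\tau N$,
 \item $L=\bigcup_{i\in\bbZ}\tau^{i}P=\bigcup_{i\in\bbZ}\tau^{i}N$,
\end{enumerate}
and the following discreteness condition holds:
\begin{equation}
 P\cap N\text{ is finite}. \tag{D}\label{eq:D}
\end{equation}
Its \emph{index} is $q(L):=[P:\tau P]$, and its \emph{windows} are the groups $L[i,j]:=\tau^{i}P\cap\tau^{j}N$ $(i,j\in\bbZ)$. A subgroup $M\le L$ is \emph{invariant} if $\tau M=M$.
\end{definition}

Each window is commensurable with $P\cap N$ and hence finite. We have
\[
 \tau L[i,j]=L[i+1,j+1]\qquad\text{and}\qquad L[i,j]\le L[i',j']\quad (i'\le i,\ j\le j').
\]
In particular, $|L[i,j]|$ depends only on $j-i$. Also, $L=\bigcup_{n}L[-n,n]$ is locally finite. Replacing $N$ with $\tau^{n}N$ yields another window system of the same index. We refer to this operation as \emph{shifting} by $n$.

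\begin{proposition}\label{prop:basic}
Let $L$ be a window system of index $q$.
\begin{enumerate}[(i)]
 \item\label{item:ratio} For all sufficiently large $n$, we have $|L[0,n+1]|=q\,|L[0,n]|$.
 \item\label{item:finite} The group $L$ is finite if and only if $q=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ratio $|L[0,n+1]|/|L[0,n]|$ equals the index of $L[1,n+1]=L[0,n+1]\cap\tau P$ in $L[0,n+1]$. This is the size of the $L[0,n+1]$-orbit of the trivial coset in the finite set $P/\tau P$. As $P$ is the ascending union of the groups $L[0,n]$, it equals $q$ for large $n$. Part \ref{item:finite} follows since $L=\bigcup_{n}L[-n,n]$ and $|L[-n,n]|=|L[0,2n]|$.
\end{proof}

\subsection{Compatibility}

We say that a window system is \emph{compatible} if it satisfies
\begin{equation}
 L[i,j]=L[i,m]\,L[m,j]\qquad\text{for all } i\le m\le j. \tag{C}\label{eq:C}
\end{equation}
As with the condition of the same name in \cite{Tor23}, this says that large pieces are governed by small ones. The next proposition is a discrete analogue of the first step of Willis' tidying procedure \cite{Wil94}.

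\begin{proposition}\label{prop:compatible}
Let $L$ be a window system of index $q$. After shifting by any sufficiently large number, $L$ satisfies \eqref{eq:C}. If $L$ satisfies \eqref{eq:C} then
\begin{enumerate}[(i)]
 \item\label{item:order} $|L[i,j]|=|L[0,0]|\,q^{j-i}$ for all $i\le j$,
 \item\label{item:generation} $L[i,j]$ is generated by the groups $\tau^{m}L[0,1]$ $(i\le m<j)$ for all $i<j$,
 \item\label{item:np} $L=NP$, and
 \item\label{item:sections} every simple section of a window is a section of $\Sym(q)$ or of $L[0,0]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $f(n):=|L[0,n]|$. For $i\le m\le j$ we have $L[i,m]\cap L[m,j]=L[m,m]$, so the subset $L[i,m]L[m,j]$ of $L[i,j]$ has $f(m-i)f(j-m)/f(0)$ elements. Hence \eqref{eq:C} holds if and only if $f(n+1)/f(n)$ is constant for $n\ge 0$. By Proposition~\ref{prop:basic}, this is the case after a large shift, and the constant is necessarily $q$. This proves the first assertion and \ref{item:order}.

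Part \ref{item:generation} follows by iterating \eqref{eq:C}, and \ref{item:np} from $L[-n,n]=L[-n,0]L[0,n]$.

For \ref{item:sections}, let $n\ge 1$ and let $C$ be the normal core of $L[0,n-1]$ in $L[0,n]$. Then $L[0,n]/C$ embeds into $\Sym(q)$. A simple section of $L[0,n]$ is a section of $L[0,n]/C$ or of $C\le L[0,n-1]$. Conclude by induction on $n$.
\end{proof}

Window systems are closed under subgroups and quotients, and the index is multiplicative. This will allow us to argue by induction on the index.

\begin{proposition}\label{prop:subquotient}
Let $L$ be a window system and $M\le L$ an invariant subgroup.
\begin{enumerate}[(i)]
 \item\label{item:sub} With $P\cap M$ and $N\cap M$, the group $M$ is a window system. Its windows are $M[i,j]=M\cap L[i,j]$.
 \item\label{item:quot} If $M$ is normal then $L/M$ is a window system with $PM/M$ and $NM/M$, and $q(L)=q(M)\,q(L/M)$. In particular, $q(M)<q(L)$ if $M$ has infinite index.
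 \item\label{item:acc} The invariant subgroups of $L$ satisfy the ascending chain condition.
\end{enumerate}
\end{proposition}

\begin{proof}
Part \ref{item:sub} is immediate.

In \ref{item:quot}, only \eqref{eq:D} needs checking. It is insensitive to shifting, so we may assume that $M$ satisfies \eqref{eq:C}. Then $M=(N\cap M)(P\cap M)$. Suppose $xM=yM$ with $x\in P$ and $y\in N$. Write $y^{-1}x=y'x'$ with $y'\in N\cap M$ and $x'\in P\cap M$. Then $xx'^{-1}=yy'$ lies in $P\cap N$, and so $xM\subseteq(P\cap N)M$. Thus $PM\cap NM=(P\cap N)M$, which is finite modulo $M$. Furthermore,
\[
 [P:\tau P]=[P:(\tau P)(P\cap M)]\cdot[(\tau P)(P\cap M):\tau P]=q(L/M)\,q(M).
\]
The last claim of \ref{item:quot} now follows from Proposition~\ref{prop:basic}\ref{item:finite}.

As to \ref{item:acc}, the union of an ascending chain of invariant subgroups is invariant. By \ref{item:sub} and Proposition~\ref{prop:compatible}\ref{item:generation}, it is generated by the $\tau$-translates of a finite subgroup, and that subgroup lies in some member of the chain.
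\end{proof}

\subsection{Universality}\label{sec:universality}

\begin{proposition}\label{prop:lattice_to_window}
Let $\Gamma$ act geometrically on $\DL_{r}(d)$ through a homomorphism to $\calA_{r}(d)$. Then $\Gamma$ has a normal subgroup $L$ with $\Gamma/L\cong\bbZ^{r-1}$ which is a window system whose index is a power of $d$.
\end{proposition}

\begin{proof}
The values of $\beta$ on the $r$ components define a homomorphism from $\Gamma$ to the group $Z\cong\bbZ^{r-1}$ of integer $r$-tuples with sum $0$. Let $L$ be its kernel. The heights map the vertices of $\DL_{r}(d)$ equivariantly onto $Z$, so the image of $\Gamma$ has finite index in $Z$. Hence $\Gamma/L\cong\bbZ^{r-1}$, and some $t\in\Gamma$ maps to $(-(r-1)k,k,\ldots,k)$ with $k\ge 1$. Let $x_{i}$ be the vertex of height $0$ on the axis of $t$ in the $i$-th tree, and put
\[
 \tau(g):=tgt^{-1},\qquad P:=L_{x_{1}},\qquad N:=L_{x_{2}}\cap\cdots\cap L_{x_{r}}.
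\]
The vertex $tx_{1}$ is a descendant of $x_{1}$, whereas $tx_{i}$ is an ancestor of $x_{i}$ for $i\ge 2$. As a vertex has finitely many descendants of a given height, this gives part (i) of Definition~\ref{def:window}. Part (ii) holds because an element of $L$ fixes all sufficiently high ancestors of each $x_{i}$. Finally, $P\cap N$ fixes the vertex $(x_{1},\ldots,x_{r})$, so \eqref{eq:D} holds.

We show that $q:=q(L)$ equals $D:=d^{(r-1)k}$. An element of $\Gamma$ that maps a vertex of $\DL_{r}(d)$ to one with the same heights lies in $L$. Hence $L$ has finitely many orbits on the vertices all of whose heights are $0$, and therefore on the set $H$ of vertices of height $0$ in the first tree. Let $H_{n}\subseteq H$ consist of the descendants of $t^{-n}x_{1}$. Then $|H_{n}|=D^{n}$ and $H$ is the ascending union of the $H_{n}$. An element of $L$ that maps a point of $H_{n}$ into $H_{n}$ fixes $t^{-n}x_{1}$, that is, it lies in $\tau^{-n}P$. So the $\tau^{-n}P$-orbits on $H_{n}$ are the non-empty intersections of $H_{n}$ with $L$-orbits. Choose $n$ such that $H_{n}$ contains representatives $y_{1},\ldots,y_{s}$ of all $L$-orbits on $H$. Then
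\[
 D^{n+1}=\sum\nolimits_{j}[\tau^{-n-1}P:L_{y_{j}}]=q\sum\nolimits_{j}[\tau^{-n}P:L_{y_{j}}]=qD^{n}.\qedhere
\]
\end{proof}

For $r=2$ and $i\le j$, the window $L[i,j]$ is the stabilizer in $L$ of the pair $(t^{i}x_{1},t^{j}x_{2})$. It acts on the finite subgraph of $\DL_{2}(d)$ spanned by the vertices whose entries are equal to or descend from $t^{i}x_{1}$ and $t^{j}x_{2}$ respectively. This is the tetrahedron mentioned in the introduction.

\begin{proposition}\label{prop:window_to_lattice}
Let $L$ be a window system of index $q\ge 2$. Then $L\rtimes_{\tau}\bbZ$ acts geometrically on $\DL_{2}(q)$.
\end{proposition}

\begin{proof}
Assume \eqref{eq:C}. Then $[\tau N:N]=q$, since this index equals $[L[-n,1]:L[-n,0]]$ for large $n$. Declare $g\tau^{i}P$ $(g\in L,\ i\in\bbZ)$ to be a vertex of height $-i$ with parent $g\tau^{i-1}P$. Likewise, declare $g\tau^{i}N$ to be a vertex of height $i$ with parent $g\tau^{i+1}N$. Every vertex has $q$ children, and by Definition~\ref{def:window}(ii) any two vertices of the same kind have a common ancestor. So we obtain two $(q+1)$-regular trees with distinguished ends, on which $L$ acts by left multiplication and $\bbZ$ acts through $\tau$. The vertices of their horocyclic product are the pairs $(g\tau^{i}P,g'\tau^{i}N)$. Since $L=NP$, the group $L\rtimes_{\tau}\bbZ$ acts transitively on them, and the stabilizer of $(P,N)$ is $P\cap N$.
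\end{proof}

\subsection{Examples}

\begin{example}\label{ex:lamplighter}
Let $F$ be a non-trivial finite group, $L:=\bigoplus_{\bbZ}F$ and $\tau$ the shift. Let $P$ and $N$ consist of the elements supported on the non-negative and the negative integers respectively. This is a window system of index $|F|$. Hence $F\wr\bbZ$ acts geometrically on $\DL_{2}(|F|)$.
\end{example}

The next example resembles \cite[Section 4.1]{Tor23} in requiring local data to be constant on the blocks of a partition. Here, the partition depends on the window and gains one block at each step. The partitions are those behind the Sturmian sequences of Morse--Hedlund \cite{MH40}.

\begin{example}\label{ex:rotation}
Let $F$ be a non-trivial finite group and $\alpha\in(0,1/2)$ irrational. Let $L_{\alpha}$ be the group of right-continuous step functions $f:\bbR/\bbZ\to F$ whose finitely many jumps lie in $\bbZ\alpha$, and put $(\tau f)(x):=f(x-\alpha)$. Let $P$ and $N$ consist of the functions whose jumps lie in $\{n\alpha\mid n\ge 0\}$ and $\{n\alpha\mid n\le 0\}$ respectively.

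The map which records the two one-sided limits at $0$ is a homomorphism from $P$ onto $F\times F$, and $\tau P$ is the preimage of the diagonal. So $[P:\tau P]=|F|$, and similarly $[\tau N:N]=|F|$. The group $P\cap N$ consists of the constant functions. Thus $L_{\alpha}$ is a window system of index $|F|$. For $i\le j$, the window $L_{\alpha}[i,j]\cong F^{j-i+1}$ consists of the functions that are constant on each of the arcs into which the points $i\alpha,\ldots,j\alpha$ cut the circle. In particular, \eqref{eq:C} holds.
\end{example}

\begin{remark}\label{rem:not_contraction}
In Example~\ref{ex:rotation}, a constant function with non-central value is fixed by $\tau$ and acts non-trivially on both trees of Proposition~\ref{prop:window_to_lattice}. So neither $\tau$ nor $\tau^{-1}$ contracts the closure of $L_{\alpha}$ in the automorphism group of either tree. This happens for every non-abelian $p$-group $F$.
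\end{remark}

\begin{theorem}\label{thm:rotation}
Let $F$ be a non-abelian finite simple group. There are continuum many pairwise non-isomorphic finitely generated groups which are quasi-isometric to $F\wr\bbZ$ and all of whose proper quotients are cyclic.
\end{theorem}

\begin{proof}
Put $\Gamma_{\alpha}:=L_{\alpha}\rtimes\langle t\rangle$, where $t$ acts as $\tau$. By Proposition~\ref{prop:window_to_lattice} and Example~\ref{ex:lamplighter}, this group is finitely generated and quasi-isometric to $F\wr\bbZ$. By an \emph{arc} we mean a half-open arc with distinct endpoints in $\bbZ\alpha$. For an arc $J$ and $a\in F$, let $a_{J}\in L_{\alpha}$ be equal to $a$ on $J$ and trivial elsewhere, and put $F_{J}:=\{a_{J}\mid a\in F\}$.

Let $M\unlhd\Gamma_{\alpha}$ be non-trivial. An element of $\Gamma_{\alpha}\backslash L_{\alpha}$ conjugates $F_{J}$ to $F_{J'}$ with $J'$ disjoint from $J$ whenever $J$ is short enough. As $L_{\alpha}$ has trivial center, its centralizer in $\Gamma_{\alpha}$ is therefore trivial. So $M\cap L_{\alpha}$ contains some $f\neq 1$. Let $J_{0}$ be an arc on which $f$ is constant and non-trivial. For every arc $J\subseteq J_{0}$, the group $M\cap F_{J}$ is normal in $F_{J}$ and contains $[f,F_{J}]\neq 1$, so $F_{J}\le M$. Every sufficiently short arc has a $\bbZ\alpha$-translate inside $J_{0}$, and the corresponding groups $F_{J}$ generate $L_{\alpha}$. Hence $L_{\alpha}\le M$ and $\Gamma_{\alpha}/M$ is cyclic.

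Now put $J:=[0,\alpha)$ and $J':=[\alpha,1)$. By Proposition~\ref{prop:compatible}\ref{item:generation}, the elements $t$, $a_{J}$ and $a_{J'}$ $(a\in F)$ generate $\Gamma_{\alpha}$. They define an epimorphism onto $\Gamma_{\alpha}$ from a finitely generated free group which does not depend on $\alpha$. Fix non-commuting $a,b\in F$. Then $a_{J}$ commutes with $t^{n}b_{J}t^{-n}$ if and only if $J\cap(J+n\alpha)=\emptyset$. By equidistribution, the set of such $n$ has density $1-2\alpha$. So the kernel of the epimorphism determines $\alpha$. A countable group admits only countably many epimorphisms from a finitely generated group. Hence the $\Gamma_{\alpha}$ fall into continuum many isomorphism classes.
\end{proof}

\section{Structure Theory of Window Systems}\label{sec:structure}

We now prove Theorem~\ref{thm:structure}. Both main steps concern a descending series of invariant subgroups and follow the same pattern. If some term has infinite index, we use induction on the index $q$. Otherwise, we first show that the series becomes stationary, and then use \eqref{eq:C} to find windows that are too small for their complexity.

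\subsection{Finite Quotients}

\begin{lemma}\label{lem:finite_quotients}
Let $L$ be a window system of index $q$. Suppose that some invariant normal subgroup $R$ of finite index is contained in every subgroup of index at most $q$. Then the invariant normal finite index subgroups of $L$ have bounded index.
\end{lemma}

\begin{proof}
Assume \eqref{eq:C}. Let $M\unlhd L$ be invariant of finite index. Then $L[-n,n]M=L$ for large $n$, and applying $\tau^{n}$ gives $L[0,2n]M=L$. Let $c(M)$ be the least $c\ge 0$ with $L[0,c]M=L$.

Suppose $c(M)>c(R)$ and put $H:=L[0,c(M)-1]M$. This is a proper subgroup of $L=L[0,c(M)]M$, of index at most $[L[0,c(M)]:L[0,c(M)-1]]=q$. So $H$ contains $R$. It also contains $L[0,c(R)]$, and hence $H=L$, a contradiction. Therefore $c(M)\le c(R)$ and $[L:M]\le|L[0,c(R)]|$.
\end{proof}

\subsection{Solvability and Exponent}

\begin{lemma}\label{lem:not_perfect}
Let $L\neq 1$ be a window system whose finite subgroups are $e$-solvable. Then $D_{e}(L)\neq L$.
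\end{lemma}

\begin{proof}
Assume \eqref{eq:C}, put $q:=q(L)$ and suppose $D_{e}(L)=L$. As $D_{e}$ commutes with ascending unions, there is $c\ge 1$ with $L[0,1]\le D_{e}(L[-c,1+c])$. Applying powers of $\tau$ and Proposition~\ref{prop:compatible}\ref{item:generation}, we obtain
\[
 L[i,j]\le D_{e}(L[i-c,j+c])\qquad\text{for all } i<j.
\]
By induction, $L[0,1]\le D_{e}^{k}(L[-kc,1+kc])$ for all $k\in\bbN$. The group $L[0,1]$ is non-trivial because its translates generate $L$. Lemma~\ref{lem:length} now gives
\[
 |L[0,0]|\,q^{2kc+1}=|L[-kc,1+kc]|\ge m^{(k-m!)/2}\qquad\text{for all } k,m\in\bbN.
\]
This is false for $m>q^{4c}$ and $k$ large.
\end{proof}

\begin{theorem}\label{thm:solvable}
Let $L$ be a window system and $e\in\bbN$. If every finite subgroup of $L$ is $e$-solvable then so is $L$.
\end{theorem}

\begin{proof}
We argue by induction on $q:=q(L)$. If $q=1$ then $L$ is finite and there is nothing to prove. Let $q>1$. The groups $L_{k}:=D_{e}^{k}(L)$ are invariant and normal. If some $L_{k}$ has infinite index then $q(L_{k})<q$ by Proposition~\ref{prop:subquotient}. In this case, $L_{k}$ is $e$-solvable by induction and hence so is $L$.

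Suppose instead that every $L_{k}$ has finite index. Let $H\le L$ have index at most $q$, and let $C$ be its normal core. The group $L/C$ has order at most $q!$. It is the image of a finite subgroup of $L$ and hence $e$-solvable. Thus $L_{q!}\le C\le H$, and Lemma~\ref{lem:finite_quotients} applies with $R:=L_{q!}$. The indices $[L:L_{k}]$ are therefore bounded, so $D_{e}(L_{k})=L_{k}$ for some $k$. Since $L_{k}$ is infinite, this contradicts Lemma~\ref{lem:not_perfect}.
\end{proof}

\begin{corollary}\label{cor:exponent}
Every window system has finite exponent.
\end{corollary}

\begin{proof}
Let $L$ be a window system of index $q$ which satisfies \eqref{eq:C}, and let $e$ be the exponent of $\Sym(q)\times L[0,0]$. By Proposition~\ref{prop:compatible}\ref{item:sections} and Section~\ref{sec:finite_groups}, all finite subgroups of $L$ are $e$-solvable. By Theorem~\ref{thm:solvable}, the series
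\[
 L\ \ge\ L^{e}\ \ge\ D_{e}(L)\ \ge\ D_{e}(L)^{e}\ \ge\ D_{e}^{2}(L)\ \ge\ \cdots
\]
of characteristic subgroups reaches $1$. Each factor is abelian or has exponent dividing $e$. An abelian factor is a window system by Proposition~\ref{prop:subquotient}. It is thus generated by the translates of a finite subgroup and has finite exponent as well.
\end{proof}

\subsection{Nilpotency}

For normal subgroups $M,A\unlhd L$, we write $[M,{}_{0}A]:=M$ and $[M,{}_{k+1}A]:=[[M,{}_{k}A],A]$.

\begin{proposition}\label{prop:unipotent}
Let $L$ be a window system and let $M,A\unlhd L$ be invariant. Suppose that $M$ and $\overline{A}:=A/C_{A}(M)$ are elementary abelian $p$-groups. Then $[M,{}_{k}A]=1$ for some $k$.
\end{proposition}

\begin{proof}
Regard $M$ as an additively written module over the commutative ring $\bbF_{p}\overline{A}$, whose augmentation ideal we denote by $I$. The groups $M_{k}:=[M,{}_{k}A]=I^{k}M$ are invariant and normal in $L$. We argue by induction on $q(M)$. If $M$ is finite then $\overline{A}$ is a finite $p$-group, so $I$ is nilpotent. If some $M_{k}$ has infinite index in $M$ then $q(M_{k})<q(M)$, and the induction hypothesis applies to $M_{k}$ and $A$. It remains to rule out that $M$ is infinite and all $M_{k}$ have finite index in $M$. Suppose this is the case.

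We first show that $(M_{k})_{k}$ becomes stationary. The kernel $\overline{A}_{0}$ of the action of $\overline{A}$ on the finite group $M/M_{2}$ has finite index. Pick a finite subgroup $B\le\overline{A}$ with $\overline{A}=B\overline{A}_{0}$, and let $I_{B}$ be the augmentation ideal of $\bbF_{p}B$. For $a\in\overline{A}_{0}$, commutativity gives $(a-1)M_{k}=I^{k}(a-1)M\subseteq M_{k+2}$. From $ba-1=(b-1)a+(a-1)$ we therefore get
\[
 M_{k+1}\subseteq I_{B}M_{k}+M_{k+2}\qquad\text{for all } k\ge 0.
\]
By induction on $k$, it follows that $M_{k}\subseteq I_{B}^{k}M+M_{k+1}$. As $I_{B}$ is nilpotent, $M_{k}=M_{k+1}$ for some $k$. Thus $V:=M_{k}$ is infinite and satisfies $V=[V,A]$.

Shift so that the window system $V$ satisfies \eqref{eq:C}. The group $A[i,j]$ normalizes $V[i,j]$, as both lie in $L[i,j]$. Since $V=[V,A]$, there is $c\ge 1$ such that $V[0,1]$ is contained in $\big[V[-c,1+c],A[-c,1+c]\big]$. Applying powers of $\tau$ and Proposition~\ref{prop:compatible}\ref{item:generation} to $V$ yields
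\[
 V[i,j]\le\big[V[i-c,j+c],A[i-c,j+c]\big]\qquad\text{for all } i<j.
\]
Put $V_{n}:=V[-nc,1+nc]$ and $A_{n}:=A[-nc,1+nc]$. Then $V_{j}\le[V_{j+1},A_{n}]$ for all $j<n$, and hence $0\neq V_{0}\le[V_{n},{}_{n}A_{n}]$. The group $A_{n}$ acts on $V_{n}$ through a finite elementary abelian $p$-group, so $\dim V_{n}\ge 2^{n/(p-1)}$ by Lemma~\ref{lem:loewy}. However, $\dim V_{n}$ is an affine function of $n$ by Proposition~\ref{prop:compatible}\ref{item:order}. This is the desired contradiction.
\end{proof}

\begin{theorem}\label{thm:nilpotent}
Let $L$ be a window system. If $L$ is a $p$-group then it is nilpotent.
\end{theorem}

\begin{proof}
We show that $L$ has non-trivial center whenever $L\neq 1$. By Proposition~\ref{prop:subquotient}, the same then holds for all quotients of $L$ by invariant normal subgroups, and the upper central series reaches $L$ after finitely many steps.

By Theorem~\ref{thm:solvable} with $e=1$, the group $L$ is solvable. A non-trivial solvable $p$-group has a non-trivial characteristic elementary abelian subgroup, namely the set of elements of order dividing $p$ in the last non-trivial term of its derived series. By Proposition~\ref{prop:subquotient}\ref{item:acc}, we can therefore choose a non-trivial, invariant, elementary abelian subgroup $M\unlhd L$ whose centralizer $C:=C_{L}(M)$ is maximal among the centralizers of all such subgroups.

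Suppose $C\neq L$. Then $L/C$ has a non-trivial characteristic elementary abelian subgroup $A/C$. By Proposition~\ref{prop:unipotent}, the series $([M,{}_{k}A])_{k}$ has a last non-trivial term. This term is invariant, elementary abelian and normal in $L$, and it is centralized by $A\gneq C$. That contradicts the choice of $M$. Hence $C=L$ and $M$ is central.
\end{proof}

The results of this section combine as follows.

\begin{theorem}\label{thm:structure}
Let $L$ be a window system of index $q$. Then
\begin{enumerate}[(i)]
 \item\label{item:structure_exponent} $L$ has finite exponent,
 \item\label{item:structure_solvable} if $q$ has solvable support, $L$ has a characteristic solvable subgroup of finite index, and
 \item\label{item:structure_nilpotent} if $q$ is a power of the prime $p$, then $L$ has a characteristic nilpotent $p$-subgroup of finite index.
\end{enumerate}
\end{theorem}

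\begin{proof}
Part \ref{item:structure_exponent} is Corollary~\ref{cor:exponent}. For the other parts, assume \eqref{eq:C} and put $m:=|L[0,0]|$ and $K_{n}:=L[-n,n]$. Then $|K_{n}|=mq^{2n}$.

In the situation of \ref{item:structure_solvable}, the order of every non-abelian composition factor of $K_{n}$ is divisible by a prime that does not divide $q$. So $K_{n}$ has at most $\log_{2}m$ such factors, each of order at most $\max(q!,m)$ by Proposition~\ref{prop:compatible}\ref{item:sections}. The quotient of $K_{n}$ by its solvable radical embeds into the automorphism group of its socle, which is a direct product of non-abelian simple groups. Its order is therefore bounded independently of $n$. By Lemma~\ref{lem:radical}, the group $L$ has a characteristic subgroup of finite index whose finite subgroups are solvable. This subgroup is a window system, and so it is solvable by Theorem~\ref{thm:solvable}.

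In the situation of \ref{item:structure_nilpotent}, a Sylow $p$-subgroup of $K_{n}$ has index at most $m$, so its normal core has index at most $m!$. By Lemma~\ref{lem:radical}, the group $L$ has a characteristic $p$-subgroup of finite index. It is nilpotent by Theorem~\ref{thm:nilpotent}.
\end{proof}

\section{Applications}\label{sec:applications}

We apply Theorem~\ref{thm:structure} to lattices in horocyclic products, to the quasi-isometry class of a lamplighter group, and to $\bbZ$-systems.

\subsection{Lattices in Horocyclic Products}

\begin{theorem}\label{thm:lattices}
Let $\Gamma$ act geometrically on $\DL_{r}(d)$. Then there are a finite index subgroup $\Gamma_{0}\le\Gamma$ and a subgroup $L_{0}\unlhd\Gamma_{0}$ with $\Gamma_{0}/L_{0}\cong\bbZ^{r-1}$ such that
\begin{enumerate}[(i)]
 \item $L_{0}$ is locally finite of finite exponent,
 \item $L_{0}$ is solvable if $d$ has solvable support, and
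 \item $L_{0}$ is a nilpotent $p$-group if $d$ is a power of the prime $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:bnw}, we may pass to a finite index subgroup and assume that $\Gamma$ acts through $\calA_{r}(d)$. Let $L\unlhd\Gamma$ be the window system of Proposition~\ref{prop:lattice_to_window}, whose index is a power of $d$. Theorem~\ref{thm:structure} provides a characteristic finite index subgroup $L_{0}\le L$ with the three asserted properties. It is normal in $\Gamma$, and $\Gamma/L_{0}$ is an extension of $\bbZ^{r-1}$ by a finite normal subgroup. Such a group has a finite index subgroup isomorphic to $\bbZ^{r-1}$. Let $\Gamma_{0}$ be its preimage in $\Gamma$.
\end{proof}

\subsection{The Quasi-Isometry Class of a Lamplighter Group}

\begin{theorem}\label{thm:qi}
Let $F$ be a non-trivial finite group and $\Gamma$ a finitely generated group quasi-isometric to $F\wr\bbZ$. Then $\Gamma$ has a finite index subgroup $L\rtimes\bbZ$ such that
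\begin{enumerate}[(i)]
 \item $L$ is locally finite of finite exponent,
 \item $L$ is solvable if $|F|$ has solvable support, and
 \item $L$ is a nilpotent $p$-group if $|F|$ is a power of the prime $p$.
\end{enumerate}
In particular, $\Gamma$ satisfies a law of the form $[x^{m},y^{m}]^{e}=1$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:efw}, a finite index subgroup of $\Gamma$ acts geometrically on $\DL_{2}(d)$, where $d$ and $|F|$ have the same prime divisors. Apply Theorem~\ref{thm:lattices} with $r=2$, and note that an extension with quotient $\bbZ$ splits. For the law, let $m$ be the index of the normal core of $L\rtimes\bbZ$ in $\Gamma$, and $e$ the exponent of $L$.
\end{proof}

The ``only if'' parts of the following corollary rest on Erschler's observation.

\begin{corollary}\label{cor:sharp}
Let $F$ be a non-trivial finite group. Every finitely generated group quasi-isometric to $F\wr\bbZ$ is
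\begin{enumerate}[(i)]
 \item virtually solvable if and only if $|F|$ has solvable support,
 \item virtually nilpotent-by-abelian if and only if $|F|$ is a prime power.
\end{enumerate}
\end{corollary}

\begin{proof}
The conditions are sufficient by Theorem~\ref{thm:qi}. Conversely, let $S$ be a finite group whose prime divisors all divide $|F|$. Choose a cyclic group $C$ such that $E:=S\times C$ has order $|F|^{k}$ for some $k\in\bbN$. By Example~\ref{ex:lamplighter}, the group $E\wr\bbZ$ is quasi-isometric to $F^{k}\wr\bbZ$, which has index $k$ in $F\wr\bbZ$.

We claim that $E$ is a section of $[H,H]$ for every finite index subgroup $H\le E\wr\bbZ$. We may assume that $H$ is normal, of index $n$. Let $t$ generate $\bbZ$, and let $\Delta\cong E$ be the diagonal subgroup of the copies of $E$ at the positions $0,n,\ldots,(n-1)n$. As $t^{n}\in H$, the $n$ components of an element $\delta\in\Delta$ have the same image modulo $H$. So the image of $\delta$ is an $n$-th power in a group of order $n$, and $\Delta\le H$. The commutators of $t^{n^{2}}$ with the elements of $\Delta$ lie in $[H,H]$. They generate a subgroup of $\Delta\times t^{n^{2}}\Delta t^{-n^{2}}$ which projects onto $\Delta$. This proves the claim.

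If $|F|$ does not have solvable support, take $S$ to be non-abelian simple. Then $E\wr\bbZ$ is not virtually solvable. If $|F|$ has two distinct prime divisors $p$ and $\ell$, take $S:=C_{p}\wr C_{\ell}$, which is not nilpotent. Then $E\wr\bbZ$ is not virtually nilpotent-by-abelian.
\end{proof}

The claim in the proof also shows that there is no bound on the exponent or the nilpotency class of $L$ in terms of $F$: Every finite $p$-group $S$ is a section of $L$ for some group in the quasi-isometry class of $C_{p}\wr\bbZ$.

\subsection{$\bbZ$-Systems}

A \emph{$\bbZ$-system} is a group $X$, together with subgroups $(X_{n})_{n\in\bbZ}$ that generate $X$ and an automorphism $\tau$, such that $\tau X_{n}=X_{n+2}$ for all $n$ and the product map
\[
 X_{i}\times X_{i+1}\times\cdots\times X_{j}\to\langle X_{i},\ldots,X_{j}\rangle
\]
is bijective for all $i\le j$. We call it a $\bbZ$-system \emph{of finite groups}, or \emph{of finite $p$-groups}, if all $X_{n}$ are such. In a Moufang twin tree, the root groups of the roots of a twin apartment that contain a given end form a $\bbZ$-system. The group they generate is the unipotent horocyclic subgroup, see \cite{GHM16}.

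\begin{corollary}\label{cor:z_systems}
A $\bbZ$-system of finite groups has finite exponent. A $\bbZ$-system of finite $p$-groups is nilpotent.
\end{corollary}

\begin{proof}
Put $P:=\langle X_{n}\mid n\ge 0\rangle$ and $N:=\langle X_{n}\mid n<0\rangle$. By the uniqueness of product decompositions, $P\cap N=1$ and $[P:\tau P]=[\tau N:N]=|X_{0}||X_{1}|$. Hence $X$ is a window system and Corollary~\ref{cor:exponent} applies. If all $X_{n}$ are $p$-groups then every $\langle X_{i},\ldots,X_{j}\rangle$ has $p$-power order. So $X$ is a $p$-group, and it is nilpotent by Theorem~\ref{thm:nilpotent}.
\end{proof}

The window systems of Examples~\ref{ex:lamplighter} and~\ref{ex:rotation} satisfy all laws of the finite group $F$. A nilpotent group of finite exponent also lies in a variety generated by a finite group. Theorem~\ref{thm:structure} falls short of this conclusion in general.

\begin{question}\label{q:cross}
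Does every window system satisfy all laws of some finite group?
\end{question}

\end{document}
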